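\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand\LL{{\mathcal L}}
\newcommand\tL{{\widetilde{\mathcal L}}}
\newcommand\A{{\mathcal A}}
\newcommand\R{{\mathcal R}}
\newcommand\CC{{\mathcal C}}
\newcommand\OO{{\mathcal O}}
\newcommand\FF{{\mathcal F}}
\newcommand\WW{{\mathcal W}}
\newcommand\Vir{\mathfrak{Vir}}
\newcommand\Alg{\mathfrak{Alg}}
\newcommand\bAlg{\overline{\mathfrak{Alg}}}
\newcommand\nn{\mathfrak n}
\newcommand\hh{\mathfrak h}
\newcommand\pp{\mathfrak p}
\newcommand\Z{{\mathbb Z}}
\newcommand\C{{\mathbb C}}
\newcommand\ad{\operatorname{ad}}
\newcommand\gr{\operatorname{gr}}
\newcommand\Der{\operatorname{Der}}
\newcommand\Hom{\operatorname{Hom}}
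\newcommand\Ker{\operatorname{Ker}}

\begin{document}

\title[Superconformal algebras graded by a lattice]
{Kac - van de Leur conjecture in higher rank: superconformal algebras graded by a lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a graded-simple $\Z^r$-graded Lie superalgebra with components of bounded dimension, which contains a graded Virasoro subalgebra with a diagonalizable zero mode, is an algebra of vector fields on a supertorus. Unless its support lies in a half-space, it is a twisted form of a finite simple conformal superalgebra in $r$ variables. For Lie algebras we dispense with the grading: a simple uniformly cuspidal Lie algebra of countable dimension and finite Gelfand-Kirillov dimension is of Cartan type.
\end{abstract}

\maketitle

\section{Introduction}

The symmetry algebras of two-dimensional superconformal field theories consist of vector fields on a supercircle. Victor Kac and Johan van de Leur \cite{KL} conjectured that this geometry is forced by three algebraic properties: simplicity, the presence of a Virasoro subalgebra, and growth one.

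Davide Fattori and Victor Kac \cite{FK} found all finite simple conformal superalgebras. Yuly Billig \cite{B} showed that a simple superconformal algebra is spanned by the coefficients of finitely many mutually local distributions. Starting from these two results, Haibo Chen, Mingqian Liu and Yong Yang \cite{CLY} have recently proved the conjecture.

All of this concerns one even coordinate. The Lie superalgebra
$$W(m,N)=\Der\Big(\C[t_1^{\pm1},\ldots,t_m^{\pm1}]\otimes{\textstyle\bigwedge}(\xi_1,\ldots,\xi_N)\Big)$$
is simple and contains the Virasoro algebra for every $m\ge1$. It has a $\Z^m$-grading with components of bounded dimension. So do its divergence zero subalgebras for suitable volume forms. It is natural to ask whether the principle of Kac and van de Leur holds for gradings by an arbitrary lattice.

Much less is known here, even for Lie algebras. Olivier Mathieu \cite{M2} classified simple $\Z$-graded Lie algebras of finite growth. For $\Z^r$-gradings, the closest result we know is the classification by Kenji Iohara and Olivier Mathieu \cite{IM} of the graded-simple Lie algebras in which every component is one-dimensional. They do not assume a Virasoro subalgebra. The difficulty in higher rank is that a Virasoro subalgebra controls one direction of the lattice only. The algebra is then built from infinitely many distributions, and the theory of finite conformal superalgebras does not apply.

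In this paper we show that one Virasoro subalgebra is nevertheless enough.

\medskip
\noindent{\bf Theorem.} {\it Let $\LL$ be a graded-simple $\Z^r$-graded Lie superalgebra with components of bounded dimension. Suppose that $\LL$ contains a graded Virasoro subalgebra whose zero mode is diagonalizable. Then $\LL$ is a graded subalgebra of $W(m,N)$ for some $m\le r$ and some $N$. If the support of $\LL$ lies in no half-space, then $\LL$ is a twisted form of a finite simple conformal superalgebra in $r$ variables.}
\medskip

Thus locality in one direction spreads to all directions. For $r=1$ and the grading by the eigenvalues of the zero mode, the classification is due to \cite{CLY}; our concern is $r\ge2$. The proof uses neither \cite{CLY} nor the locality theorem of \cite{B}, but it starts from the same identity of Billig and Futorny \cite{BF} as the latter. We do not enumerate the algebras supported in a half-space, and we do not study isomorphisms between twisted forms.

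For Lie algebras the method needs no grading. Theorem \ref{ungraded} places in Cartan's four series every simple Lie algebra of countable dimension and finite Gelfand-Kirillov dimension on which a Virasoro subalgebra acts by cuspidal modules of bounded length.

The main idea is to pass to the semiclassical limit of the multiplication algebra of $\LL$. There the Virasoro distribution becomes an exponential polynomial. The base of the exponential serves as a first coordinate function, and it produces a functional with a finite-dimensional coadjoint orbit. For the Virasoro algebra itself, the link between Poisson ideals, exponential polynomials and finite-dimensional orbits was found by Alexey Petukhov and Susan Sierra \cite{PS}.

We state the results precisely in Section 2. In Section 3 we prove an associative form of locality. In Section 4 we introduce symbols of distributions and settle the ungraded case. We bound the number of odd coordinates in Section 5, construct the action on a supertorus in Section 6, and complete the classification in Section 7.

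\section{Superconformal algebras graded by a lattice}

The ground field is $\C$. The centerless Virasoro algebra $\Vir$ has a basis $\{e_n\,|\,n\in\Z\}$ with $[e_n,e_k]=(k-n)e_{n+k}$. We write $\LL=\LL^0\oplus\LL^1$ for the parity decomposition, and we put $G=\LL^0$. Ideals and subalgebras respect parity. ``Almost all'' means all but finitely many. Let $\Lambda=\Z^r$.

\begin{definition}
A $\Lambda$-graded Lie superalgebra $\LL=\bigoplus_{\delta\in\Lambda}\LL_\delta$ is called a $\Lambda$-graded superconformal algebra if

\noindent (S1) $G$ contains $\Vir$, and $e_n\in\LL_{n\gamma}$ for some $\gamma\in\Lambda$ and all $n$,

\noindent (S2) $\ad e_0$ is diagonalizable,

\noindent (S3) $\dim\LL_\delta\le c$ for a constant $c$ and all $\delta$.

\noindent It is graded-simple if it has no graded ideals other than $0$ and $\LL$.
\end{definition}

\begin{theorem}\label{fields}
Let $\LL$ be a graded-simple $\Lambda$-graded superconformal algebra.

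(a) $\LL$ is isomorphic to a graded subalgebra of some $W(m,N)$. Here the variables $t_i,\xi_j$ are homogeneous and the degrees of $t_1,\ldots,t_m$ are linearly independent.

(b) There is a homomorphism with dense image from $\LL$ to an infinite-dimensional simple linearly compact Lie superalgebra.
\end{theorem}

For the simple linearly compact Lie superalgebras we refer to \cite{K}.

A \emph{conformal superalgebra in $r$ variables} is a $\Z/2\Z$-graded module $\CC$ over $H=\C[\partial_1,\ldots,\partial_r]$ with a bracket $[a_\lambda b]\in\CC[\lambda_1,\ldots,\lambda_r]$ such that
\begin{gather*}
[\partial_ia_\lambda b]=-\lambda_i[a_\lambda b],\qquad [a_\lambda\partial_ib]=(\lambda_i+\partial_i)[a_\lambda b],\\
[a_\lambda b]=\mp[b_{-\lambda-\partial}a],\qquad
[a_\lambda[b_\mu d]]=[[a_\lambda b]_{\lambda+\mu}d]\pm[b_\mu[a_\lambda d]].
\end{gather*}
The lower signs are taken when both $a$ and $b$ are odd. These are the super versions of the Lie pseudoalgebras over $H$ of \cite{BDK}. We call $\CC$ \emph{finite} if it is finitely generated over $H$.

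Suppose that $\CC=\bigoplus_j\CC^j$ is graded by a finite quotient of $\Lambda$. For $\beta\in j$, denote by $a_\beta$ the image of $a\in\CC^j$ in $\CC^j/\sum_i(\partial_i+\beta_i)\CC^j$. The direct sum of these spaces over all $\beta\in\Lambda$ is a $\Lambda$-graded Lie superalgebra $\Alg(\CC)$ with the bracket
\begin{equation}\label{modes}
[a_\alpha,b_\beta]=\big([a_\lambda b]\big|_{\lambda=\alpha}\big)_{\alpha+\beta}.
\end{equation}
We call its quotient $\bAlg(\CC)$ by the center a \emph{twisted form} of $\CC$.

By a half-space we mean a set $\{\ell\ge{\rm const}\}$, where $\ell$ is a non-zero real linear form on $\Lambda$.

\begin{theorem}\label{main}
Let $\LL$ be a graded-simple $\Lambda$-graded superconformal algebra whose support $\{\delta\,|\,\LL_\delta\ne0\}$ lies in no half-space. Then $\LL\cong\bAlg(\CC)$ as a graded algebra, where $\CC$ is a finite simple conformal superalgebra in $r$ variables, graded by a finite quotient of $\Lambda$.

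Conversely, every such $\bAlg(\CC)$ is graded-simple and satisfies (S3).
\end{theorem}

The finite simple $\CC$ are listed in \cite{FK} for $r=1$, and in \cite{BDK} for every $r$ when the odd part is zero.

\begin{example}\normalfont
The algebra $W(r,N)$ satisfies the hypotheses of Theorem \ref{main}. So does the Block algebra with the basis $\{x_\alpha\,|\,\alpha\in\Z^2\}$ and the bracket $[x_\alpha,x_\beta]=\det(\alpha+\rho,\beta+\rho)x_{\alpha+\beta}$, for generic $\rho\in\C^2$. The algebra $\Der\C[t^{\pm1},y]$ is supported in a half-plane and is covered by Theorem \ref{fields} only.
\end{example}

Now we drop the grading.

\begin{definition}
A Lie superalgebra containing $\Vir$ in its even part is called uniformly cuspidal if, for some constant $c$, it is a sum of $\Vir$-submodules on each of which $e_0$ is diagonalizable with eigenspaces of dimension at most $c$.
\end{definition}

This class includes all algebras spanned by primary fields. Among them are the algebras $\LL(A)$ attached in \cite{B} to quasi-Poisson algebras $A$ of any dimension with diagonalizable $P$ and $Q$.

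It also includes the $\Lambda$-graded superconformal algebras. Indeed, such an algebra is the sum of the submodules
\begin{equation}\label{strings}
M_{\delta,s}=\bigoplus_{n\in\Z}\{x\in\LL_{\delta+n\gamma}\,|\,[e_0,x]=(n+s)x\},\qquad\delta\in\Lambda,\ s\in\C.
\end{equation}

The Gelfand-Kirillov dimension of $\LL$ is $\sup_X\limsup_k\log_k\dim X^{[k]}$. Here $X$ runs over the finite-dimensional subspaces, and $X^{[k]}$ is the span of the brackets of at most $k$ elements of $X$. Under (S3) it is at most $r$.

\begin{theorem}\label{ungraded}
Let $\LL$ be a simple uniformly cuspidal Lie algebra of countable dimension and of finite Gelfand-Kirillov dimension $g$. Then $\LL$ is a dense subalgebra in one of the Lie algebras $W_m$, $S_m$, $H_m$, $K_m$ of formal vector fields in $m\le2g+2$ variables.
\end{theorem}

\begin{example}\normalfont
Uniformity is essential. Let $\mathcal D$ be the algebra of differential operators on $\C^*$. The Lie algebra $\mathcal D/\C$ is simple, has Gelfand-Kirillov dimension $2$, and is a union of cuspidal $\Vir$-modules. It satisfies no polynomial identity, so it does not embed in any $W_m$.
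\end{example}

We need two facts about weight $\Vir$-modules with bounded multiplicities. By Mathieu \cite{M1}, the simple ones are subquotients of the tensor modules $e_nv_k=(k+\alpha n)v_{n+k}$, and the non-trivial ones contain every non-zero weight of their $\Z$-coset. Hence a module with multiplicities at most $c$, supported on one coset, has length at most $2c$. The second fact is the following.

\begin{theorem}[\cite{BF}]\label{BF}
For every $l$ there is $N$ such that the elements
$$\sum_{i=0}^N(-1)^i\binom Ni e_{p+i}e_{q-i},\qquad p,q\in\Z,$$
annihilate every weight $\Vir$-module with bounded multiplicities and of length at most $l$.
\end{theorem}

\section{Locality in the multiplication algebra}

In this section and the next, $\LL$ is graded-simple, satisfies (S1), and is uniformly cuspidal. We allow $r=0$, which is the setting of Theorem \ref{ungraded}.

Let $\A$ be the image of $U(\LL)$ in $\operatorname{End}\LL$, and let $\A_0\subset\A_1\subset\ldots$ be the image of the standard filtration. In formulas inside $\A$ we write $x$ for $\ad x$. Put $E(z)=\sum_n\ad e_n\,z^{-n}$. By Theorem \ref{BF}, a power of $z-w$ annihilates $E(z)E(w)$.

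Recall that $(z-w)^N$ annihilates $\sum f(p,q)z^{-p}w^{-q}$ if and only if all the functions $j\mapsto f(p+j,q-j)$ are polynomials of degree less than $N$.

\begin{proposition}\label{loc}
For every $K$ there is $N$ such that $$(z-w)^NE(z)\,u\,E(w)=0\quad\text{for all }u\in\A_K.$$
\end{proposition}

\begin{proof}
We write $X\sim0$ if $X$ is annihilated by a power of $z-w$. All exponents below are bounded in terms of $K$. We use induction on $K$, the case $K=0$ being known.

First we claim that it is enough to annihilate
$$X=E(z)\,u\,E(w)E(w')$$
by a power of $(z-w)(z-w')$. A power of $w-w'$ annihilates $X$, so it then follows that $X\sim0$. Exchanging $w$ and $w'$, we see that $E(z)uE(w')E(w)$ is annihilated by powers of $z-w'$ and of $w'-w$, so it is also $\sim0$. Taking coefficients in $w'$, we get $E(z)u[e_k,E(w)]\sim0$. The claim follows from the identity $2E(w)=[e_0,E(w)]-w^{-1}[e_1,E(w)]$.

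Let $u=x\in\LL$. Applying Theorem \ref{BF} to the vector $x$, we get $[E(z),[E(w),x]]\sim0$ in $\A$. Hence
$$E(z)xE(w)+E(w)xE(z)\sim0.$$
Multiply by $E(w')$ on the right. The second term is then annihilated by a power of $z-w'$. This settles $K=1$.

Now let $u=u'x$, where $u'$ is a product of $K-1\ge1$ elements of $\LL$. The coefficients of $a(w)=[E(w),x]$ lie in $\ad\LL$, so those of the supercommutator $[a(w),u']$ lie in $\A_{K-1}$. By induction, a power of $z-w'$ annihilates $E(z)[a(w),u']E(w')$. On the other hand, the cases $0$, $1$ and $K-1$ give
$$E(z)a(w)u'E(w')\sim0,\qquad E(z)u'a(w)E(w')\sim-X.$$
Thus a power of $(z-w)(z-w')$ annihilates $X$.
\end{proof}

We identify a distribution with its sequence of coefficients. Let $\R$ be the span of the sequences
$$n\mapsto u\cdot e_{n+k},\qquad u\in U(\LL),\ k\in\Z.$$
It is an $\LL$-module via $(xa)_n=[x,a_n]$, and it contains $e=(e_n)$. It is graded by the subspaces $\R_\delta=\{a\,|\,a_n\in\LL_{\delta+n\gamma}\text{ for all }n\}$. The terms of its elements span the ideal generated by $\Vir$, which is $\LL$.

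The space $\R$ is spanned by sequences with $[e_0,a_n]=(n+s)a_n$, $s\in\C$. Therefore $\R$ is a $\C[n]$-module, and $\LL$ acts $\C[n]$-linearly. Proposition \ref{loc} implies that
\begin{equation}\label{poly}
j\mapsto\ad a_{p+j}\ad b_{q-j}\ \text{ is a polynomial for all }a,b\in\R.
\end{equation}

The algebra $\gr\A$ is a Poisson superalgebra, and the symbol map $\sigma:\LL\to\A_1/\A_0$ preserves brackets.

\begin{proposition}\label{nonnil}
The element $\sigma(e_0)$ is not nilpotent in $\gr\A$.
\end{proposition}

\begin{proof}
Suppose that $\sigma(e_0)^k=0$. If $D$ is a derivation of a commutative $\C$-algebra and $f^k=0$, then $f^{k-j}(Df)^{2j-1}=0$ by induction on $j$. In particular $(Df)^{2k-1}=0$.

Apply this to $D=\{y,\cdot\}$, where $y$ is an even element in the tensor product of $\LL$ with a Grassmann algebra, and linearize in $y$. We find that any product of $2k-1$ elements of $\sigma([e_0,\LL])$ is zero.

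Take $a,b\in\R$ whose terms are eigenvectors of $\ad e_0$ as above. For almost all $j$, both $a_{p+j}$ and $b_{q-j}$ lie in $[e_0,\LL]$. By (\ref{poly}) and interpolation, $\ad a_p\ad b_q$ is a linear combination of the products with such $j$. So every product of two elements of $\ad\LL$ is a sum of products of two elements of $\ad[e_0,\LL]$. It follows that $\gr\A$ vanishes in degrees $\ge2k$, that is, $\A=\A_{2k-1}$.

By Proposition \ref{loc}, a single power of $z-w$ now annihilates all the series $E(z)(\ad e_0)^mE(w)$. However,
$$\ad e_{-q}(\ad e_0)^m\ad e_q\,(e_0)=-2q^{m+2}e_0$$
has degree $m+2$ in $q$. This is a contradiction for large $m$.
\end{proof}

\section{Symbols of distributions}

Choose a minimal prime ideal $P$ of $\gr\A$ that does not contain $\sigma(e_0)$. It is $\Lambda$-graded, since $\Lambda$ is torsion-free. Let $B$ be the localization of $\gr\A$ at the even $\Lambda$-homogeneous elements outside $P$.

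Then $B$ is a $\Lambda$-graded Poisson superalgebra with nilradical $\nn=PB$, and every homogeneous element outside $\nn$ is invertible. Even derivations preserve $\nn$, so $G$ acts on $\overline B=B/\nn$. The map $\sigma:\LL\to B$ is injective because $\LL$ is graded-simple. The map $\Vir\to\overline B$ is injective because $\Vir$ is simple.

\begin{lemma}\label{t}
There are an even invertible element $t\in B_\gamma$ and a polynomial $p_e\in B_0[n]$ such that $\sigma(e_n)=t^np_e(n)$ for all $n$.
\end{lemma}

\begin{proof}
Let $v\in B_\gamma$ be even and invertible, for instance $v=\sigma(e_1)/\sigma(e_0)$. The sequence $s_n=v^{-n}\sigma(e_n)$ lies in the even part of $B_0$, which is a commutative local ring. It satisfies
\begin{equation}\label{quad}
\sum_{i=0}^N(-1)^i\binom Nis_{p+i}s_{q-i}=0.
\end{equation}
For fixed $q$, this is a linear recurrence with invertible coefficients.

Over the algebraic closure of the residue field, we thus have $s_n=\sum_i\tau_i^nf_i(n)$ with distinct $\tau_i\ne0$ and non-zero polynomials $f_i$. Equation (\ref{quad}) says that a power of the difference of the two shift operators annihilates $s\otimes s$. Hence there is only one $\tau_i$. Being Galois invariant, it belongs to the residue field.

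Multiply $v$ by a lift of this element, and call the result $t$. With $v=t$, the sequence $s$ is a polynomial modulo $\nn$, say of degree $d$.

Let $\Delta$ be the difference operator. By the recurrence, the values of $\Delta^{d+1}s$ generate a finitely generated ideal $J$. It is contained in $\nn$, so it is nilpotent. Modulo $J$, the sequence $\Delta^ds$ is an invertible constant. Apply $\Delta^k$ in $p$ and $\Delta^d$ in $q$ to (\ref{quad}). We see that if $\Delta^ks$ has values in $J^i$, then $\Delta^{k+N}s$ has values in $J^{i+1}$. Therefore $s$ is a polynomial.
\end{proof}

Define
$$\theta(x)=t^{-1}\{\sigma(x),t\},\qquad x\in\LL,$$
and extend $\theta$ to an algebra homomorphism $S(\LL)\to B$. By Lemma \ref{t} and the Leibniz rule, every $a\in\R$ satisfies $\sigma(a_n)=t^np_a(n)$ for a polynomial $p_a\in B[n]$, and
\begin{equation}\label{act}
p_{xa}=n\,\theta(x)\,p_a+\{\sigma(x),p_a\}.
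\end{equation}
The polynomial $p_a$ determines $a$. We let $D$ be the degree of $p_e$, and $\pi\ne0$ its leading coefficient.

Let $\bar\theta$ be the reduction of $\theta$ modulo $\nn$, and let $\OO=\bar\theta(S(G))$. This is a graded domain. Comparing leading coefficients in (\ref{act}) modulo $\nn$, for $x=e_k$ and $a=e$, we get $\bar\theta(e_k)=t^k$.

Every character $\chi:\OO\to\C$ defines an even functional
$$\mu_\chi=\chi\circ\bar\theta\in\LL^*,\qquad\mu_\chi(e_0)=1.$$
The \emph{rank} of $\mu\in\LL^*$ is the rank of the form $\mu([x,y])$, or equivalently the codimension of the stabilizer of $\mu$.

The next argument adapts Joseph's proof of the Bernstein inequality (see \cite{C}).

\begin{proposition}\label{even}
If $\LL$ has Gelfand-Kirillov dimension $g$, then the form $\mu_\chi([x,y])$ has rank at most $2g+2$ on $G$.
\end{proposition}

\begin{proof}
Write $\mu=\mu_\chi$. Let $x_1,\ldots,x_m\in G$ be such that the matrix $\mu([x_i,x_j])$ is non-singular. Let $M_k\subset\R$ be spanned by the results of applying at most $k$ of these elements to $e$. By (\ref{act}), an element $a\in M_k$ is determined by $a_0,\ldots,a_{D+k}$. These are sums of brackets of length $O(k)$ in the $x_i$ and $e_0,e_1,e_2$. Hence $\dim M_k=O(k^{g+1+\varepsilon})$ for every $\varepsilon>0$.

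Suppose that $u\in U(G)$ has degree at most $j$, has symbol $f\in S^j(G)$, and satisfies $ue=0$. The coefficient of $n^{D+j}$ in $p_{ue}$ is $\theta(f)\pi$. So no homogeneous component of $\theta(f)$ is invertible. Thus $\bar\theta(f)=0$, and $f(\mu)=0$.

Let $b\ne0$ be a linear combination of ordered monomials of degree at most $k$ in the $x_i$. We claim that $bM_k\ne0$. Assume the contrary, and let $f\in\C[x_1,\ldots,x_m]$ be the symbol of $b$. For $l\le k$, the commutators $[x_{i_1},\ldots[x_{i_l},b]\ldots]$ annihilate $e$. Therefore
\begin{equation}\label{van}
\{x_{i_1},\ldots\{x_{i_l},f\}\ldots\}(\mu)=0.
\end{equation}
Take for $l$ the order of vanishing of $f$ at $\mu$. The left side of (\ref{van}) is then obtained from the lowest term of the Taylor expansion of $f$ by applying the constant vector fields $\sum_j\mu([x_i,x_j])\,\partial/\partial x_j$. These span all directions, so (\ref{van}) fails for some choice of indices. The claim follows.

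Thus $\binom{k+m}m\le\dim M_k\cdot\dim M_{2k}$ for all $k$, which gives $m\le2g+2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ungraded}]
The algebra $\OO$ has countable dimension, so it has a character $\chi$. The stabilizer of $\mu_\chi$ has codimension at most $2g+2$, and it is proper because $\LL$ is perfect. Embed it in a maximal subalgebra.

This subalgebra contains no non-zero ideal. Hence $\LL$ embeds densely in its completion with respect to the associated filtration, and the completion is an infinite-dimensional primitive linearly compact Lie algebra. By Cartan's theorem (see \cite{G}), it is one of $W_m$, $S_m$, $H_m$, $K_m$, or an extension of $S_m$ or $H_m$ by the Euler field. Here $m$ is the codimension of the maximal subalgebra. The two extensions are excluded since $\LL$ is perfect.
\end{proof}

\section{Odd coordinates}

From now on, $\LL$ is a graded-simple $\Lambda$-graded superconformal algebra. The goal of this section is to find $\chi$ such that $\mu_\chi$ has finite rank on the odd part as well. This requires more than a growth estimate, since infinitely many odd variables of sparse degrees generate an algebra with components of bounded dimension.

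\begin{lemma}\label{rank}
Let $\delta\in\Lambda$.

(a) There is $k$ such that each $a\in\R_\delta$ satisfies $a_n\in[e_{n-k},\LL_{\delta+k\gamma}]$ for almost all $n$.

(b) The coefficients of all $p_a$, $a\in\R_\delta$, lie in a space $Y_\delta$ of dimension at most $c(D+2)$. The $\C[n]$-module $\R_\delta$ is free of rank at most $c$.

(c) $\dim\OO_\delta\le1$.
\end{lemma}

\begin{proof}
At most $c$ of the modules $M_{\delta,s}$ in (\ref{strings}) are infinite-dimensional, and almost all terms of $a$ lie in their sum. Choose $k$ with $k+s\ne0$ for each of them. On a non-trivial composition factor, $e_{n-k}$ maps the basis vector of weight $k+s$ to $k+s+\alpha(n-k)$ times the basis vector of weight $n+s$. This scalar is non-zero for almost all $n$, which proves (a).

By (a), we may take for $Y_\delta$ the span of the coefficients of the polynomials attached to the sequences $[e_{n-k},x]$, $x\in\LL_{\delta+k\gamma}$. They have degree at most $D+1$. Thus $\R_\delta$ embeds in $Y_\delta[n]$. Elements that are independent over $\C[n]$ have linearly independent $n$-th terms for almost all $n$. This gives (b).

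For $f\in S(G)$ of degree $\delta$ we have $\theta(f)\pi\in Y_\delta$, and $\theta(f)\pi=0$ implies $\bar\theta(f)=0$. So the dimensions of the $\OO_\delta$ are bounded. Two independent elements of $\OO_\delta$ would give $k+1$ independent elements of $\OO_{k\delta}$ for every $k$. This proves (c).
\end{proof}

Let $\Gamma$ be the support of $\OO$. It is a semigroup containing $\pm\gamma$. Let $\Lambda_1$ be the group generated by $\Gamma$, and let $\Lambda_0=\Gamma\cap(-\Gamma)$. By Lemma \ref{rank}(c), we may identify the subalgebra of $\overline B$ obtained by inverting the homogeneous elements of $\OO$ with the group algebra $\C[\Lambda_1]$. We denote its basis by $t^\delta$, and arrange that $t^\gamma=t$.

We shall use two characters of $\OO=\C[\Gamma]$. The character $\chi_1$ sends every $t^\delta$ to $1$. The character $\chi_0$ sends $t^\delta$ to $1$ for $\delta\in\Lambda_0$, and to $0$ otherwise. Put $\mu_i=\mu_{\chi_i}$.

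Let $\Pi^i$ be the quotient of $\LL^1$ by the kernel of the symmetric form $\mu_i([x,y])$. It is graded by $\Lambda/\Lambda_i$, and the form pairs $\Pi^i_\beta$ with $\Pi^i_{-\beta}$.

\begin{lemma}\label{cliff}
Let $i\in\{0,1\}$.

(a) Every $\Pi^i_\beta$ is finite-dimensional.

(b) For each non-zero $\kappa\in\Lambda/\Lambda_i$, there are only finitely many $\beta$ with $\Pi^i_\beta\ne0$ and $\Pi^i_{\beta+\kappa}\ne0$.
\end{lemma}

\begin{proof}
Let $z_1,\ldots,z_s$ be odd $\Lambda$-homogeneous elements. We claim that the Clifford algebra of the form $\mu_i([z_j,z_l])$ has a non-zero $\Lambda/\Lambda_i$-graded module whose components have dimension at most $2c(s+2)$.

For $k\in\frac12\Z$ put
$$F_k=\{a\in\R\,|\,\deg p_a\le k\},\qquad F'_k=\sum_Sz_SF_{k-|S|/2},$$
where $z_S$ is the ordered product over a subset $S\subset\{1,\ldots,s\}$. By (\ref{act}) we have $\LL F_k\subset F_{k+1}$. Commuting elements of $\LL$ to the right, we get
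$$F_k\subset F'_k\subset F_{k+s/2},\qquad\LL F'_k\subset F'_{k+1},\qquad z_jF'_k\subset F'_{k+1/2}.$$
Hence $S(G)$ acts on the associated graded space $\gr'\R$. The $z_j$ act on it $S(G)$-linearly, in degree $1/2$, and they satisfy $z_jz_l+z_lz_j=[z_j,z_l]$. By Lemma \ref{rank}(b), the $\Lambda$-homogeneous components of $F_k/F_{k-1}$ have dimension at most $c$. So the bihomogeneous components of $\gr'\R$ have dimension at most $c(s+2)$.

Let $\deg$ and $\deg'$ be the degrees given by the two filtrations. Choose a non-zero homogeneous $a\in\R$ that minimizes $\deg'a-\deg a$, and let $\bar a$ be its image in $\gr'\R$. Let $f\in S^k(G)$ be homogeneous with $\bar\theta(f)\ne0$. A homogeneous lift of $f$ to $U(G)$ raises $\deg$ by exactly $k$. By minimality, it raises $\deg'a$ by exactly $k$. So the annihilator of $\bar a$ in $S(G)$ is contained in $\Ker\bar\theta$.

The $S(G)$-module generated by the $z_S\bar a$ is finitely generated, and its support contains $\mu_i$. Its fiber at $\mu_i$ is therefore a non-zero graded module over the Clifford algebra.

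Consider finitely many bihomogeneous vectors whose bidegrees are congruent modulo $\Lambda_i\times\Z$. They can be brought to one bidegree by multiplying them by monomials of $S(G)$ that do not vanish at $\mu_i$; powers of $e_0$ adjust the second degree. This gives the bound, and proves the claim.

If $\Pi^i_\beta$ is infinite-dimensional, we can choose arbitrarily many $z_j$ of degrees $\pm\beta$ with a non-singular Gram matrix. A non-zero cyclic graded Clifford module then has dimension at least $2^{(s-1)/2}$, and has at most $2s+1$ components. This contradicts the claim.

If (b) fails, choose $\beta_1,\ldots,\beta_{2m}$ as in (b) such that all $\pm\beta_j$ and $\pm(\beta_j+\kappa)$ are distinct. Take $s=8m$ elements of these degrees that form hyperbolic pairs. A non-zero graded Clifford module contains the exterior algebra on generators of degrees $-\beta_j$ and $\beta_j+\kappa$, up to a shift. Its component of degree $m\kappa$ has dimension at least $\binom{2m}m$. This again contradicts the claim.
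\end{proof}

Next we need a general fact about roots. Let $\hh$ be a Cartan subalgebra of $G_0$. For $\rho=(\delta,\alpha,p)\in\Lambda\times\hh^*\times\Z/2\Z$, let $\LL(\rho)$ be the generalized weight space of weight $\alpha$ in the part of $\LL_\delta$ of parity $p$. Put
$$H_\rho=[\LL(\rho),\LL(-\rho)]\subset\hh.$$
Call $\rho$ \emph{real} if $\alpha(H_\rho)\ne0$. We extend weights by zero from $\hh=\LL(0)$ to all of $\LL$. They vanish on $[\hh,\hh]$, so the forms $\alpha([x,y])$ are $\hh$-invariant.

\begin{lemma}\label{roots}
Let $\rho$ and $\rho'$ have weights $\alpha$ and $\beta$.

(a) If $\rho$ is odd and real, then $2\rho$ is real.

(b) If none of $\rho$, $\rho'$, $\rho\pm\rho'$ is real, then $\alpha(H_{\rho'})=0$ or $\beta(H_\rho)=0$.
\end{lemma}

\begin{proof}
(a) Choose $y\in\LL(-\rho)$ that is a non-zero $\hh$-eigenvector modulo the kernel of the form $\alpha([\cdot,\cdot])$. Choose $x\in\LL(\rho)$ with $\alpha([x,y])\ne0$. Then
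$$\alpha([[x,x],[y,y]])=4\alpha([x,[[x,y],y]])=-4\alpha([x,y])^2\ne0.$$

(b) The computation is multilinear. By tensoring odd elements with distinct Grassmann generators, we may use the signs of a Lie algebra.

Let $a,b,d$ lie in three spaces $\LL(\cdot)$ whose indices are not real and add up to zero. Let $\xi$ and $\eta$ be the weights of $a$ and $b$. The three terms of the Jacobi identity $[a,[b,d]]+[b,[d,a]]+[d,[a,b]]=0$ are annihilated by $\xi$, $\eta$ and $\xi+\eta$ respectively. Applying $\xi+\eta$ to the identity, we get
\begin{equation}\label{triple}
\eta([a,[b,d]])=\xi([b,[a,d]]).
\end{equation}

Take $x\in\LL(\rho)$, $x'\in\LL(-\rho)$, $y\in\LL(\rho')$, $y'\in\LL(-\rho')$. Then
\begin{align*}
\alpha([y,[y',[x,x']]])&=-\alpha([y,[x',[y',x]]])+\alpha([y,[x,[y',x']]])\\
&=\beta([x',[y,[y',x]]])+\beta([x,[y,[y',x']]])\\
&=\beta([x',[[y,y'],x]]).
\end{align*}
The second equality is (\ref{triple}), used twice. The third holds because $\beta(H_{\rho'})=0$, so that $y$ and $y'$ preserve the form $\beta([\cdot,\cdot])$.

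Suppose that (b) fails. Choose $x$ to be a non-zero $\hh$-eigenvector modulo the kernel of $\beta([\cdot,\cdot])$, and $y'$ to be one modulo the kernel of $\alpha([\cdot,\cdot])$. Choose $x'$ and $y$ so that $T=\beta([x,x'])\,\alpha([y,y'])\ne0$. The first expression in the chain above equals $T$, and the last one equals $-T$. This is a contradiction.
\end{proof}

Let $\lambda$ be the functional that coincides with $\bar\theta$ on $\LL_0$ and vanishes on the other components. Let $G^\circ=\bigoplus_{\delta\in\Lambda_1}G_\delta$.

\begin{lemma}\label{ideal}
If $\lambda$ vanishes on a graded ideal $I$ of $G^\circ$, then so does $\mu_0$.
\end{lemma}

\begin{proof}
Otherwise there are homogeneous $x\in I$ and $y_1,\ldots,y_k\in G^\circ$ with $\bar\theta(xy_1\cdots y_k)=1$. Consider the $\C[n]$-submodule $U(G^\circ)_0\,e$ of $\R_0$. It has finite rank, and by (\ref{act}) the operator $xy_1\cdots y_k$ is injective on it. So the image of this operator contains $f(n)e$ for some polynomial $f\ne0$.

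The sequences in the image have all their terms in $I$. Hence $I$ contains $\Vir$, contrary to $\lambda(e_0)=1$.
\end{proof}

\begin{proposition}\label{odd}
The functional $\mu_0$ has finite rank.
\end{proposition}

\begin{proof}
Let $\Sigma=\{\delta\,|\,\lambda([\LL^1_\delta,\LL^1_{-\delta}])\ne0\}$. It is enough to show that $\Sigma$ is finite modulo $\Lambda_0$.

Indeed, for a coset $j$ of $\Lambda_1$, let $\LL^1_j$ be the sum of the corresponding odd components. Then $[\LL^1_j,\LL^1_{-j}]$ is a graded ideal of $G^\circ$. By Lemma \ref{ideal}, $\mu_0$ vanishes on it unless $j$ meets $\Sigma$. The rank of $\mu_0$ on $\LL^1_j\times\LL^1_{-j}$ does not exceed that of $\mu_1$, because the minors of the matrix $\bar\theta([x,y])$ on homogeneous elements are homogeneous elements of $\OO$. This rank is finite by Lemma \ref{cliff}(a). The rank on $G$ is finite by Proposition \ref{even}.

Suppose that $\Sigma$ is infinite modulo $\Lambda_0$.

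\emph{Step 1.} By Proposition \ref{even}, there is a finite set $Z\ni0$ of cosets of $\Lambda_0$ such that $G_\delta$ stabilizes $\mu_0$ whenever $\delta$ lies outside these cosets. Such a space $G_\delta$ acts on $\Pi^0$. By Lemma \ref{cliff}(b), it annihilates almost all $\Pi^0_\beta$.

Let $\mathfrak f\subset G_0$ be the sum of the spaces $[G_\delta,G_{-\delta}]$ over these $\delta$. Being finite-dimensional, $\mathfrak f$ annihilates almost all $\Pi^0_\beta$. Choose $\delta,\delta'\in\Sigma$ such that $\mathfrak f$ annihilates the corresponding components of $\Pi^0$, and such that the cosets of $2\delta$, $2\delta'$ and $\delta\pm\delta'$ are not in $Z$.

Let $\rho$ and $\rho'$ be odd, with degrees in $\delta+\Z\gamma$ and $\delta'+\Z\gamma$, and with weights $\alpha$ and $\alpha'$. Assume that $\lambda(H_\rho)\ne0$ and $\lambda(H_{\rho'})\ne0$. For $f\in\mathfrak f\cap\hh$ we have $\lambda([[f,\LL(\rho)],\LL(-\rho)])=0$. So $\ad f$ is not invertible on $\LL(\rho)$, that is, $\alpha(f)=0$. Likewise $\alpha'(f)=0$.

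The spaces $H_{2\rho}$, $H_{2\rho'}$ and $H_{\rho\pm\rho'}$ lie in $\mathfrak f\cap\hh$. So $2\rho$, $2\rho'$ and $\rho\pm\rho'$ are not real. By Lemma \ref{roots},
\begin{equation}\label{either}
\alpha(H_{\rho'})=0\quad\text{or}\quad\alpha'(H_\rho)=0.
\end{equation}

\emph{Step 2.} We move $\delta$ in the direction $\gamma$. There are odd $a\in\R_\delta$ and $b\in\R_{-\delta}$ with $\lambda([a_0,b_0])\ne0$. By (\ref{poly}) and the injectivity of $\ad$, we have $\lambda([a_n,b_{-n}])\ne0$ for all large $n$. Decomposing $a_n$ into weight components, we get odd indices $\rho_n$ of degree $\delta+n\gamma$ with $\lambda(H_{\rho_n})\ne0$. The weight $\alpha_n$ of $\rho_n$ occurs in the $\hh$-module $\{a'_n\,|\,a'\in\R_\delta\}$.

Let $f\in\hh$. By (\ref{act}), there are vectors $w_n\in Y_\delta$, of length one in some fixed norm, such that
$$n\theta(f)w_n+\{\sigma(f),w_n\}=\alpha_n(f)w_n.$$
All terms lie in a fixed finite-dimensional space, so $\alpha_n(f)/n$ is bounded. Every limit point of this sequence is an eigenvalue of multiplication by $\theta(f)$. Since $\theta(f)-\lambda(f)$ is nilpotent, we get $\alpha_n/n\to\lambda|_\hh$. In the same way, $\delta'$ gives $\rho'_n$ and $\alpha'_n$.

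\emph{Step 3.} The spaces $\sum_{n\ge k}H_{\rho_n}\subset\hh$ stabilize as $k\to\infty$, and their limit contains an element $f$ with $\lambda(f)\ne0$. Fix $l$ so large that $\alpha'_l(f)\ne0$. Since $\lambda(H_{\rho'_l})\ne0$, we have $\alpha_n(H_{\rho'_l})\ne0$ for all large $n$. By (\ref{either}), $\alpha'_l(H_{\rho_n})=0$ for all large $n$. Hence $\alpha'_l(f)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fields}(b)]
Embed the stabilizer of $\mu_0$ in a maximal subalgebra of $\LL$. The completion with respect to the associated filtration is a primitive linearly compact Lie superalgebra, and $\LL$ has dense image in it.

The algebra $\Vir$ generates $\LL$ as an ideal, so $\LL$ has no non-zero finite-dimensional quotients. Thus the completion is infinite-dimensional and has no proper open ideals. By \cite[Theorem 1.5]{CK}, an infinite-dimensional primitive linearly compact Lie superalgebra has an open ideal that is the tensor product of a simple one, $S$, with a finite-dimensional Grassmann algebra. Our completion equals this ideal, so it maps onto $S$.
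\end{proof}

\section{Vector fields on a supertorus}

We write $x(f)=\{\sigma(x),f\}$ for the action of $G$ on $\overline B$. The definition of $\theta$ gives
\begin{equation}\label{cocycle}
\bar\theta([x,y])=x(\bar\theta(y))-y(\bar\theta(x)).
\end{equation}

\begin{proposition}\label{der}
The action of $G$ preserves $\OO$, and hence $\C[\Lambda_1]$.
\end{proposition}

\begin{proof}
Let $x,y\in G$ be homogeneous, and put $X=\bar\theta(x)$, $Y=\bar\theta(y)$. We must show that $x(Y)\in\OO$. This is clear if $Y=0$, and it follows from (\ref{cocycle}) if $X=0$. So assume that both are non-zero.

Let $d$ and $\bar\pi$ be the degree and the leading coefficient of $p_e$ modulo $\nn$. For $a=x^ky^le$, write
$$p_a\equiv n^{d+k+l}X^kY^l\bar\pi\sum_{i\ge0}q_i(k,l)n^{-i}\pmod\nn,\qquad q_i(k,l)\in\overline B_0.$$
Then $q_0=1$, and (\ref{act}) gives
$$q_i(k+1,l)-q_i(k,l)=\Big(k\frac{x(X)}{X^2}+l\frac{x(Y)}{XY}+\frac{x(\bar\pi)}{X\bar\pi}\Big)q_{i-1}(k,l)+\frac{x(q_{i-1}(k,l))}X.$$
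There is a similar recurrence for $q_i(0,l)$. By induction, $q_i$ is a polynomial in $k,l$ of degree at most $2i$, and its part of degree $2i$ is $Q^i/i!$, where
$$Q=\frac{k^2}2\,\frac{x(X)}{X^2}+kl\,\frac{x(Y)}{XY}+\frac{l^2}2\,\frac{y(Y)}{Y^2}.$$

Put $s=c(D+2)$. By Lemma \ref{rank}(b), the exterior product $q_0\wedge\ldots\wedge q_s$ over $\C$ vanishes for all $k,l\ge0$. Taking its part of highest degree, we see that $1,Q,\ldots,Q^s$ are linearly dependent for all $k,l$. Since $\overline B_0$ is a field, all values of $Q$ lie in $\C$. Hence $x(Y)\in\C XY$.
\end{proof}

Let $\mathfrak t=\Hom(\Lambda,\C)$ act on $\LL$ and on $\C[\Lambda_1]$ by the degree derivations, and put $\tL=\LL\rtimes\mathfrak t$. For $\mu\in\LL^*$ and $x\in\tL$ we have $\LL x\mu\subset x\LL\mu+\LL\mu$. So the functionals of finite rank form an $\tL$-submodule of $\LL^*$.

\begin{lemma}\label{mu1}
The support of $\LL$ lies in finitely many cosets of $\Lambda_1$, and $\mu_1$ has finite rank.
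\end{lemma}

\begin{proof}
An even element whose degree is not in $\Lambda_1$ acts on $\C[\Lambda_1]$ by zero. So do its brackets with $G$, and hence it stabilizes $\mu_0$. By Proposition \ref{odd} and the PBW theorem, $U(\LL)\mu_0$ is supported on finitely many cosets of $\Lambda_1$.

A homogeneous element outside these cosets generates a graded ideal contained in $\Ker\mu_0$, so it is zero. The second claim now follows from Proposition \ref{even} and Lemma \ref{cliff}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{fields}(a)]
We use a graded version of the realization by coinduction \cite{Bl}. Let $\pp^0$ consist of the even elements of $\tL$ whose vector fields vanish at the point $\chi_1$ of the torus $\operatorname{Spec}\C[\Lambda_1]$. It is the common kernel of the functionals $\nu_\beta(x)=\chi_1(x(t^\beta))$, which depend additively on $\beta\in\Lambda_1$. We have $\tL^0=\pp^0+\mathfrak t$. Put
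$$\pp^1=\{x\in\LL^1\,|\,[x,\LL^1]\subset\pp^0\}.$$
Then $\pp=\pp^0\oplus\pp^1$ is a subalgebra, graded by $\Lambda/\Lambda_1$.

Let $y\in G_\beta$ satisfy $\bar\theta(y)=t^\beta$, and choose $\tau\in\mathfrak t$ with $y-\tau\in\pp^0$. By (\ref{cocycle}),
$$\nu_\beta(x)=\mu_1([x,y])+\mu_1([\tau,x]),\qquad x\in G.$$
Such $\beta$ generate $\Lambda_1$, so all $\nu_\beta|_\LL$ lie in $\tL\mu_1$ and have finite rank. Consequently $\pp^1$ has finite codimension $N$ in $\LL^1$. Moreover, every functional vanishing on $\pp$ restricts to an element of $U(\tL)\mu_1$. Choose a homogeneous basis $z_1,\ldots,z_N$ of a complement to $\pp^1$.

The space $\Hom_{U(\pp)}(U(\tL),\C)$ is a supercommutative algebra, on which $\tL$ acts by derivations. Let $\FF_\delta$ consist of those $\varphi$ in it which are supported on the degrees congruent to $-\delta$ modulo $\Lambda_1$, and which satisfy $\tau\varphi=\tau(\delta)\varphi$ for $\tau\in\mathfrak t$. Then $\FF=\bigoplus\FF_\delta$ is a $\Lambda$-graded algebra, and $\LL$ acts on it by graded derivations.

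For $\tau\in\mathfrak t\cap\pp$, the second condition on $\varphi$ follows from the first. By the PBW theorem, an element of $\FF_\delta$ is thus given by arbitrary values on the monomials $z_S$ of degree congruent to $-\delta$. In particular, an element of $\FF_0$ that vanishes at $1$ is nilpotent.

Let $\beta_1,\ldots,\beta_m$ be a basis of $\Lambda_1$. Choose even $t_i\in\FF_{\beta_i}$ with $t_i(1)=1$; they are invertible. Choose odd $\xi_j\in\FF_{-\deg z_j}$ with $\xi_j(z_l)=\delta_{jl}$. In each degree, the products of a Laurent monomial in the $t_i$ with a monomial in the $\xi_j$ are triangular with respect to the $z_S$. So they form a basis, and
$$\FF=\C[t_1^{\pm1},\ldots,t_m^{\pm1}]\otimes{\textstyle\bigwedge}(\xi_1,\ldots,\xi_N).$$

The map sending $\varphi\in\FF_\delta$ to $\varphi(1)t^\delta$ identifies $\FF/(\xi_1,\ldots,\xi_N)$ with $\C[\Lambda_1]$ as a $G$-module. Hence $e_0$ acts non-trivially, and the homomorphism $\LL\to\Der\FF=W(m,N)$ is injective.
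\end{proof}

\section{Conformal superalgebras in several variables}

Put $\WW=\Der\FF$. For $\beta\in\Lambda_1$, the symbol $t^\beta$ now denotes the Laurent monomial of degree $\beta$ in $\FF$.

A \emph{polynomial section} over a coset $\delta+\Lambda_1$ is a family $s_\beta\in\WW_\beta$ such that $t^{\delta-\beta}s_\beta$ is a polynomial function of $\beta$ with values in $\WW_\delta$. Polynomial sections over $\delta+\Z\gamma$ are defined in the same way. In these trivializations, the bracket $\WW_\alpha\times\WW_\beta\to\WW_{\alpha+\beta}$ is a polynomial of degree at most one in $(\alpha,\beta)$.

\begin{lemma}\label{line}
Every $a\in\R_\delta$ is a polynomial section over $\delta+\Z\gamma$.
\end{lemma}

\begin{proof}
In $B$ we have $\theta(a_n)=t^{n-1}\{p_a(n),t\}$, so $\mu_1(a_n)$ is a polynomial in $n$. This holds for every element of $\R$. Therefore $\nu(a_n)$ is a polynomial for every $\nu\in U(\tL)\mu_1$.

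For $\varphi\in\FF$, the functional $x\mapsto\varphi(z_Sx)$ belongs to $U(\tL)\mu_1$. To see this, commute $x$ to the left, and reduce the resulting element of $\LL$ modulo $\pp$. Thus the values of $a_n(t_i)$ and $a_n(\xi_j)$ on the $z_S$ are polynomials in $n$. The same is true for $t^{-n\gamma}$, and the lemma follows.
\end{proof}

Assume from now on that the support of $\LL$ lies in no half-space. By Lemma \ref{mu1}, the group $\Lambda/\Lambda_1$ is finite.

\begin{lemma}\label{group}
$\Gamma=\Lambda_1$.
\end{lemma}

\begin{proof}
Otherwise some non-zero real linear form $\ell$ is non-negative on $\Gamma$. Fix a basis of $\Lambda\otimes\mathbb Q$ contained in $\Gamma$. If $y\in G_\kappa$ acts non-trivially on $\OO$, then $y(t^\beta)\ne0$ for some $\beta$ in this basis, and so $\kappa+\beta\in\Gamma$. Thus $\ell$ is bounded below on the degrees of such $y$.

For homogeneous $u\in U(\LL)$, consider the action of $u$ on $\WW_\beta$, followed by the reduction $\WW\to\Der\C[\Lambda_1]$ modulo the $\xi_j$. On each coset of $\Lambda_1$ it is given by a matrix that is polynomial in $\beta$. By Hilbert's basis theorem, the rows of all these matrices are generated by the rows coming from finitely many elements $u_i$.

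If $0\ne x\in\LL_\beta$, then $u\cdot x=e_0$ for some homogeneous $u$. Hence some $u_i\cdot x$ has a non-zero reduction. So $\ell$ is bounded below on the support of $\LL$, a contradiction.
\end{proof}

The following step carries locality from the direction $\gamma$ to the whole lattice.

\begin{proposition}\label{section}
There is a non-zero polynomial section over $\Lambda_1$ with all its values in $\LL$.
\end{proposition}

\begin{proof}
Put $V=\WW_0$. For $\beta\in\Lambda_1$, Lemma \ref{line} lets us regard $\R_\beta$ as a submodule of $V[n]$. Let $U_\beta\subset V(n)$ be its span over $\C(n)$.

Let $x\in G_\kappa$ satisfy $\bar\theta(x)=t^\kappa$. Then $x$ maps $U_\beta$ to $U_{\beta+\kappa}$ by an operator of the form
\begin{equation}\label{step}
n\big(\phi_x+X(\beta)/n\big).
\end{equation}
Here $X(\beta)$ is affine in $\beta$, and $\phi_x$ is multiplication by $t^{-\gamma-\kappa}x(t^\gamma)\in\FF_0$, which is unipotent. So (\ref{step}) is invertible over $\C(n)$. By Lemma \ref{group}, the degrees $\kappa$ of such $x$ generate $\Lambda_1$ as a semigroup. Hence all $U_\beta$ have the same positive dimension, and the maps (\ref{step}) between them are bijective.

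Choose $x_1,\ldots,x_s$ as above whose degrees $\kappa_i$ generate the group $\Lambda_1$. Write $\beta=\sum k_i\kappa_i$, with integers $k_i$ that depend linearly on $\beta$. Apply $x_1^{k_1}$, then $x_2^{k_2}$, and so on, using inverse operators when $k_i<0$. Dropping the powers of $n$, we get
$$U_\beta=g(\beta)U_0,\qquad g(\beta)=\sum_{j\ge0}g_j(\beta)n^{-j}.$$
Each $g_j$ is a polynomial in $\beta$. Indeed, in each variable $k_i$ it satisfies a first order recurrence with the unipotent matrix $\phi_{x_i}$, and the inhomogeneous term is a polynomial by induction on $j$. Since $g_0(\beta)$ is unipotent, the coefficients of $g(\beta)^{-1}$ are polynomials too.

By Lemma \ref{rank}(a), every $U_\beta$ contains a non-zero sequence of the form $[e_{n-k},y]$. Its degree in $n$ is bounded by a constant $D'$, independent of $\beta$. Now consider the condition
$$g(\beta)^{-1}v\in U_0\otimes_{\C(n)}\C((1/n))$$
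on a vector $v\in V[n]$ of degree at most $D'$. It is equivalent to $v\in U_\beta$. It is a system of linear equations in finitely many unknowns, with coefficients polynomial in $\beta$, and it has a non-zero solution for every $\beta\in\Lambda_1$. So its maximal minors vanish identically, and it has a non-zero polynomial solution $v(\beta;n)$.

Fix $\beta$. The values at integers of the elements of $U_\beta\cap V[n]$ span a $\Vir$-submodule $M$ of $\bigoplus_n\WW_{\beta+n\gamma}$. Some non-zero polynomial multiplies $U_\beta\cap V[n]$ into $\R_\beta$. Hence $M/(M\cap\LL)$ is finite-dimensional, and $\Vir$ acts on it trivially. We conclude that
$$[e_0,\,t^{\beta+n\gamma}v(\beta;n)]\in\LL\qquad\text{for all }\beta\in\Lambda_1,\ n\in\Z.$$
By (\ref{step}) with $x=e_0$, this family is not identically zero. A suitable fixed $n$ gives the required section.
\end{proof}

Now we are able to prove the classification theorem.

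\begin{proof}[Proof of Theorem \ref{main}]
We begin with the converse. Let $\CC$ be finite and simple, graded by a finite quotient of $\Lambda$. Condition (S3) is clear. Torsion elements are central, so $\CC$ is torsion-free. By interpolation in (\ref{modes}), the algebra $\Alg(\CC)$ is perfect, and the support of $\bAlg(\CC)$ is Zariski dense in $\C^r$.

Let $I$ be a graded ideal of $\Alg(\CC)$. The elements $d\in\CC^j$ with $d_\beta\in I$ for all $\beta\in j$ span an ideal of $\CC$, again by interpolation. If $b_\beta\in I$ and $a$ is homogeneous, then $d=[a_\lambda b]|_{\lambda=-\partial-\beta}$ belongs to this ideal, because $d_{\alpha+\beta}=[a_\alpha,b_\beta]$. So $I$ is either central or the whole algebra. Therefore $\bAlg(\CC)$ is graded-simple.

Now let $\LL$ be as in the theorem. For $j\in\Lambda/\Lambda_1$, let $\mathcal S^j$ be the space of polynomial sections over $j$ with values in $\LL$, and put $\mathcal S=\bigoplus\mathcal S^j$. With $(\partial_is)_\beta=-\beta_is_\beta$, it is a submodule of a free $H$-module of finite rank. For sections $s,s'$ we can write
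$$[s_\alpha,s'_\beta]=\sum_k\alpha^k\,d^{(k)}_{\alpha+\beta},$$
a finite sum over multi-indices, with polynomial sections $d^{(k)}$. By interpolation these sections have values in $\LL$. The bracket $[s_\lambda s']=\sum_k\lambda^kd^{(k)}$ makes $\mathcal S$ a finite conformal superalgebra, since its axioms are polynomial identities that hold on cosets of $\Lambda_1$.

The values of the sections span a graded ideal of $\LL$. By Proposition \ref{section}, they span $\LL$. Since $\LL$ is perfect, the values of the derived algebra $\mathcal S'$ also span $\LL$. So $\mathcal S'$ has the same rank as $\mathcal S$, and $f\mathcal S\subset\mathcal S'$ for some non-zero $f\in H$. Multiplication by $f(-\lambda)f(\lambda+\partial)$ is injective on $(\mathcal S/\mathcal S'')[\lambda]$, whence $\mathcal S''=\mathcal S'$.

Choose a maximal proper ideal $J$ of $\mathcal S'$. Then $\CC=\mathcal S'/J$ is finite and simple. The character group of $\Lambda/\Lambda_1$ acts on $\mathcal S'$. The stabilizer of $J$ in this group defines a grading of $\CC$ by a quotient of $\Lambda/\Lambda_1$.

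The conjugates of $J$ are maximal ideals with perfect quotients, so $\mathcal S'$ maps onto the direct sum of these quotients. Lift a homogeneous element of $\CC$ so that it vanishes in the other quotients, and average over the group with a character. This shows that each $(\mathcal S')^j$ maps onto the corresponding component of $\CC$. We obtain two graded surjections
$$\LL\longleftarrow\Alg(\mathcal S')\longrightarrow\bAlg(\CC).$$

Since $\mathcal S'$ is a submodule of a free module, the kernel of the first map is supported on a hypersurface. Its image in $\bAlg(\CC)$ is thus a proper graded ideal, and hence is zero. So $\LL$ maps onto $\bAlg(\CC)$. This map is an isomorphism because $\LL$ is graded-simple.
\end{proof}

We end with a problem that our method leaves open.

\medskip
\noindent{\bf Question.} {\it Let $\LL$ be a graded-simple $\Z^r$-graded Lie superalgebra satisfying (S3). Suppose that some element of $\LL_0$ has infinitely many eigenvalues on $\LL$. Must $\LL$ embed in some $W(m,N)$, even if it has no Virasoro subalgebra?}

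\begin{thebibliography}{CLY}

\bibitem[BDK]{BDK} B.~Bakalov, A.~D'Andrea, V.~G.~Kac, Theory of finite pseudoalgebras, Adv. Math. 162 (2001), 1--140.

\bibitem[B]{B} Y.~Billig, Towards Kac - van de Leur conjecture: locality of superconformal algebras, arXiv:2006.02404.

\bibitem[BF]{BF} Y.~Billig, V.~Futorny, Classification of irreducible representations of Lie algebra of vector fields on a torus, J. Reine Angew. Math. 720 (2016), 199--216.

\bibitem[Bl]{Bl} R.~J.~Blattner, Induced and produced representations of Lie algebras, Trans. Amer. Math. Soc. 144 (1969), 457--474.

\bibitem[CK]{CK} N.~Cantarini, V.~G.~Kac, Infinite dimensional primitive linearly compact Lie superalgebras, Adv. Math. 207 (2006), 328--419.

\bibitem[CLY]{CLY} H.~Chen, M.~Liu, Y.~Yang, Finite conformal models and the Kac--van de Leur conjecture, arXiv:2611.29212.

\bibitem[C]{C} S.~C.~Coutinho, A primer of algebraic $D$-modules, Cambridge University Press, 1995.

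\bibitem[FK]{FK} D.~Fattori, V.~G.~Kac, Classification of finite simple Lie conformal superalgebras, J. Algebra 258 (2002), 23--59.

\bibitem[G]{G} V.~Guillemin, Infinite dimensional primitive Lie algebras, J. Differential Geometry 4 (1970), 257--282.

\bibitem[IM]{IM} K.~Iohara, O.~Mathieu, Classification of simple Lie algebras on a lattice, Proc. London Math. Soc. 106 (2013), 508--564.

\bibitem[K]{K} V.~G.~Kac, Classification of infinite-dimensional simple linearly compact Lie superalgebras, Adv. Math. 139 (1998), 1--55.

\bibitem[KL]{KL} V.~G.~Kac, J.~van de Leur, On classification of superconformal algebras, in: Strings '88, World Scientific, 1989, 77--106.

\bibitem[M1]{M1} O.~Mathieu, Classification of Harish-Chandra modules over the Virasoro Lie algebra, Invent. Math. 107 (1992), 225--234.

\bibitem[M2]{M2} O.~Mathieu, Classification of simple graded Lie algebras of finite growth, Invent. Math. 108 (1992), 455--519.

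\bibitem[PS]{PS} A.~V.~Petukhov, S.~J.~Sierra, The Poisson spectrum of the symmetric algebra of the Virasoro algebra, Compos. Math. 159 (2023), 933--984.

\end{thebibliography}

\end{document}
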